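\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{subsection}

\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\spe}{\operatorname{sp}}
\newcommand{\Sha}{\mathrm{Sha}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}

\begin{document}
\title[Zero-cycles at almost all primes]{The local-global conjecture for zero-cycles at almost all primes via congruences of cycles}
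\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{zero-cycle, Chow group, Brauer--Manin obstruction, Albanese map, formal geometry, hypersurface}
\subjclass[2020]{Primary 14C25; Secondary 14G12, 14G20, 11G35}

\begin{abstract}
Conjecture (E) of Colliot-Th\'el\`ene, Sansuc, Kato and Saito describes, one prime $\ell$ at a time, which families of local zero-cycles on a smooth projective variety over a number field come from global ones. We prove it at all but finitely many $\ell$ for every variety whose Albanese variety has finite Tate--Shafarevich group. The result is unconditional when $H^1(X,\cO_X)=0$.

We also prove the conjecture at all primes for a positive proportion of the hypersurfaces over $\Q$ through a given rational point, in every degree $\geq 3$ and dimension $\geq 4$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

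This article studies the local-global conjecture for zero-cycles without restrictions on the geometry of the variety. We filter the zero-cycles over a $p$-adic field by congruences on an integral model, and we bound the graded pieces by differential forms on the special fiber. The main results are Theorems \ref{thm:A} and \ref{thm:B}.

\subsection{Background and motivation}

Let $X$ be a smooth projective geometrically connected variety over a number field $F$. For a place $v$, let $X_v=X\otimes_F F_v$. Put $\CH_0'(X_v)=\CH_0(X_v)$ if $v$ is finite. If $v$ is archimedean, let $\CH_0'(X_v)$ be the quotient of $\CH_0(X_v)$ by the norms from $\overline{F}_v$. For an abelian group $M$ and a prime $\ell$, write $M^\wedge_\ell=\varprojlim M/\ell^r$. The Brauer--Manin pairing gives a complex
\begin{equation}\label{eqn:E}
\CH_0(X)^\wedge_\ell\longrightarrow \prod_v \CH_0'(X_v)^\wedge_\ell\longrightarrow \Hom(\Br(X)\{\ell\},\Q/\Z).
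\end{equation}
We write $(\mathrm{E})_\ell$ for the statement that it is exact. We write $(\mathrm{E}_0)_\ell$ for the same statement with the degree zero groups $A_0(X)$ and $A_0(X_v)$. Conjectures $(\mathrm{E})$ and $(\mathrm{E}_0)$ assert these for all $\ell$. They go back to Colliot-Th\'el\`ene--Sansuc \cite{CTS} and Kato--Saito \cite{KS2}; see \cite{CT} and \cite{Wit}.

The known cases depend on special geometry. They include curves whose Jacobian has finite Tate--Shafarevich group (Saito \cite{Sa}), various fibrations \cite{Wit}, and homogeneous spaces of linear groups (Harpaz--Wittenberg \cite{HW}).

For a general variety with nonzero $2$-forms, even the middle term of \eqref{eqn:E} has been out of reach. Saito and Sato \cite{SS} control the factors with $v\nmid\ell$. The factors with $v\mid\ell$ have mostly been studied for products of curves, through Somekawa $K$-groups \cite{RS}, \cite{GL}, \cite{DL}. The work closest to ours is that of Gazaki and Hiranouchi \cite{GH}. They predicted that the Albanese kernel is $p$-divisible in good reduction over unramified $p$-adic fields, proved this for certain products of elliptic curves, and related it to the local-global conjecture. See \cite{Ga} and \cite{Wi} for further global results on such products.

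\subsection{The central result}

\begin{thm}\label{thm:A}
Let $X$ be a smooth projective geometrically connected variety over a number field $F$, with Albanese variety $A$. There is an integer $N\geq1$ such that the following hold for every prime $\ell\nmid N$.
\begin{enumerate}
\item For all finite places $v$ and all $r\geq1$, the Albanese map
$$A_0(X_v)/\ell^r\to A(F_v)/\ell^r$$
is an isomorphism.
\item If $\Sha(A)\{\ell\}$ is finite, then $(\mathrm{E})_\ell$ and $(\mathrm{E}_0)_\ell$ hold for $X$.
\end{enumerate}
\end{thm}

The hypothesis in (2) is the one already used for curves. It is empty when $H^1(X,\cO_X)=0$. Thus the conclusion is unconditional for all K3 surfaces and for all smooth complete intersections of dimension $\geq 2$.

The theorem says nothing about the primes dividing $N$. These include the primes dividing the index of $X$, so we do not address the Hasse principle for zero-cycles of degree one.

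\subsection{Hypersurfaces}

For many hypersurfaces no prime has to be excluded.

\begin{defn}\label{defn:mild}
Let $n\geq5$. A hypersurface in $\PP^n$ over a field is \emph{mild} if, over the algebraic closure, it has finitely many singular points and each of them satisfies the following condition. Write the affine equation centered at the point as $Q_2+Q_3+\cdots$, with $Q_i$ homogeneous of degree $i$. Then on every hyperplane through the origin, the restriction of $Q_2$ is irreducible and does not divide the restriction of $Q_3$.
\end{defn}

A change of affine chart alters $Q_3$ by a multiple of $Q_2$, so the condition is intrinsic. A hypersurface over a discretely valued field has \emph{mild reduction} if, in some coordinates, a primitive equation reduces to the equation of a mild hypersurface. The resulting model need not be regular.

\begin{thm}\label{thm:B}
Let $n\geq5$ and $D\geq3$.
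\begin{enumerate}
\item Let $X\subset\PP^n_F$ be a smooth hypersurface of degree $D$. Suppose that it has mild reduction at all finite places, and that $X(F_v)$ is connected or empty for all real $v$. Then $(\mathrm{E}_0)$ holds for $X$. If $X$ has a zero-cycle of degree one, then $(\mathrm{E})$ holds as well.
\item Order the integral forms of degree $D$ in $n+1$ variables by the largest absolute value of their coefficients. A positive proportion of them define smooth hypersurfaces over $\Q$ satisfying $(\mathrm{E}_0)$. Among those vanishing at $(1:0:\cdots:0)$, a positive proportion define smooth hypersurfaces satisfying $(\mathrm{E})$.
\end{enumerate}
\end{thm}

These varieties are Calabi--Yau for $D=n+1$ and of general type for $D>n+1$.

\subsection{Congruences and differential forms}

We prove both theorems by showing that the local groups are as small as possible. Let $\cX$ be a smooth projective scheme over a $p$-adic integer ring with uniformizer $\pi$. Relative curves in $\cX$, equipped with line bundles that are trivial modulo $\pi^j$, generate a group $G^j$ of zero-cycle classes (\S\ref{sec:filtration}). By Serre duality, a character of $G^j/G^{j+1}$ gives a differential form on the special fiber of each such curve. In \S\ref{sec:forms} we show that these forms depend on the lifting of the curve only through a global $2$-form. When that $2$-form is zero, they are the restrictions of a single global $1$-form.

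Several ideas come from earlier work. Lifting zero-cycles and rational equivalences along complete intersection curves is the method of Bloch \cite[Appendix]{EW} and of Kerz--Esnault--Wittenberg \cite{KEW}, who work with coefficients prime to $p$. The use of thickened fibers for the $p$-part is proposed in \cite{KEW} and pursued in \cite{Lu}. Infinitesimal displacements of zero-cycles are related to forms in \cite{GG}. For characters defined by Brauer classes, Bright and Newton \cite{BN} describe the variation on residue discs by a $1$-form and a $2$-form, namely Kato's refined Swan conductor. Our characters are not known to come from Brauer classes, so we must prove that the forms are algebraic. We do so with a version for $1$-forms of the low degree tests of coding theory (cf.\ \cite{FS}, \cite{GKS}).

\bigskip

\textbf{Conventions.}
Throughout, $K$ is a finite extension of $\Q_p$, with ring of integers $O$, uniformizer $\pi$, residue field $k$ and ramification index $e$. For a finite extension $k'/k$, we denote by $O'$ the corresponding unramified extension of $O$, and we write $\Tr=\Tr_{k'/\F_p}$. For a flat projective $O$-scheme $\cX$, the generic and special fibers are $X$ and $Y$, and $\spe:\CH_0(X)\to\CH_0(Y)$ is the specialization map. It is already defined on cycles. Varieties have positive dimension.

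\section{Some definitions and recollections}

We collect the results on zero-cycles that we quote, and then prove some lemmas over finite fields.

\subsection{Zero-cycles over finite and local fields}

\begin{thm}[Kato--Saito \cite{KS1}]\label{thm:KS}
Let $Y$ be smooth, projective and geometrically connected over a finite field $k$. The reciprocity map identifies $A_0(Y)$ with the Galois coinvariants of $\pi_1^{\rm ab}(Y_{\bar k})$, and this group is finite.
\end{thm}

\begin{cor}\label{cor:KS}
Let $Y\to B$ be a morphism to an abelian variety over $k$, and let $\ell$ be any prime. If $H^1(B_{\bar k},\Z/\ell)\to H^1(Y_{\bar k},\Z/\ell)$ is bijective, then so is $A_0(Y)\{\ell\}\to B(k)\{\ell\}$.
\end{cor}

\begin{proof}
The map on abelian pro-$\ell$ fundamental groups is bijective modulo $\ell$, and its target is a finite free $\Z_\ell$-module. Hence it is bijective, and $A_0(Y)\{\ell\}\simeq A_0(B)\{\ell\}$. The surjection $A_0(B)\to B(k)$ is bijective, because the Lang isogeny shows that the coinvariants of $\pi_1(B_{\bar k})$ have order $|B(k)|$.
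\end{proof}

\begin{thm}[Saito--Sato \cite{SS}]\label{thm:SS}
Let $\cX$ be projective over $O$ with geometrically connected generic fiber.
\begin{enumerate}
\item If $\cX$ is smooth, then $\spe:A_0(X)/m\to A_0(Y)/m$ is bijective for all $m$ prime to $p$.
\item If $\cX$ is strictly semistable, then $A_0(X)/\ell=0$ for almost all primes $\ell$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:SS}
For every smooth projective geometrically connected $X$ over $K$, we have $A_0(X)/\ell=0$ for almost all $\ell$.
\end{cor}

\begin{proof}
By de Jong \cite[Theorem 6.5]{dJ}, there is an alteration $X'\to X$ such that Theorem \ref{thm:SS}(2) applies to $X'$ over a finite extension of $K$. The degree of the alteration kills the cokernel of $A_0(X')\to A_0(X)$.
\end{proof}

Over $\mathbb{C}$ the group $A_0(X)$ is divisible. Over $\mathbb{R}$, suppose that $X(\mathbb{R})$ has $s$ connected components. Then $\CH_0'(X)\simeq(\Z/2)^s$, and $A_0(X)$ is the sum of a divisible group and $(\Z/2)^{\max(s-1,0)}$, by \cite{CTI}.

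\subsection{A Bertini lemma}

\begin{lem}\label{lem:bertini}
Let $\cX\subset\PP^M_O$ be closed and flat over $O$, with $Y$ Cohen--Macaulay of pure dimension $d$. Let $1\leq r\leq d$, and suppose that the singular locus of $Y$ is empty or has dimension $<d-r$. Let $Z\subset\cX$ be closed, finite and flat over $O$. Suppose that $Z_k$ lies in the smooth locus of $Y$ and has tangent spaces of dimension $\leq1$.

Then there are $d-r$ hypersurfaces containing $Z$ whose intersection with $\cX$ is smooth of relative dimension $r$.
\end{lem}

\begin{proof}
Suppose $d>r$. By Poonen's theorem with Taylor conditions \cite[Theorem 1.2]{Po}, there are hypersurfaces over $k$ of arbitrarily large degree that contain $Z_k$, are transversal to the smooth locus of $Y$, and miss a chosen closed point on each component of the singular locus. The conditions along $Z_k$ are consistent because $d\geq2$. Since $Z$ is flat, Serre vanishing lifts such a hypersurface of large degree to one containing $Z$. Its intersection with $\cX$ is flat and satisfies the hypotheses with $d-1$ in place of $d$. We conclude by induction.
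\end{proof}

The condition on tangent spaces holds when $Z$ is the reduced union of two sections, since $Z_k$ then has length $\leq2$.

\subsection{Testing forms on lines}

Let $\kappa=\overline{\F}_p$. A function $\F_q^d\to\kappa$ is given by a unique polynomial of degree $<q$ in each variable. The Hasse derivatives are defined by $h(x+b)=\sum_\gamma b^\gamma\,\partial^{[\gamma]}h(x)$. We use two facts.
\begin{enumerate}
\item[(H1)] A $\kappa$-vector space of functions, scalar or vector valued, that is stable under translations is stable under Hasse derivatives. Indeed, the functions $b\mapsto b^\gamma$ with all $\gamma_i<q$ are linearly independent.
\item[(H2)] If $x^{\gamma+\gamma'}$ occurs in $h$, and the addition $\gamma+\gamma'$ has no carries in base $p$, then $x^{\gamma'}$ occurs in $\partial^{[\gamma]}h$. This is Lucas' theorem.
\end{enumerate}

\begin{lem}\label{lem:lines}
Let $a:\kappa^d\to(\kappa^d)^*$ be a map of sets and let $m\geq0$. Suppose that for all $u,v\in\kappa^d$, the function $t\mapsto a(u+tv)(v)$ is a polynomial of degree $\leq m$. Then $a$ is a polynomial map of degree $\leq m+1$.
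\end{lem}

\begin{proof}
Put $B=m+1$. Suppose first that $a$ is polynomial. Scaling $(u,v)$ shows that its homogeneous parts satisfy the hypothesis. So assume that $a$ is homogeneous of degree $E>B$. The coefficients of $t^E$ and $t^{E-1}$ give
$$a(v)(v)=0,\qquad (\partial_ua)(v)(v)=0.$$
Differentiating the first identity in the direction $u$ and using the second gives $a(v)(u)=0$. This proves the bound for polynomial maps.

In general, take a power $q>2B+1$ of $p$. Let $S_q$ be the space of maps $\F_q^d\to(\kappa^d)^*$ satisfying the hypothesis for $u,v\in\F_q^d$ and $t\in\F_q$. It suffices to show that all members of $S_q$ have total degree $\leq B$. The polynomials representing $a$ over an increasing sequence of fields $\F_q$ then coincide.

Suppose that $a\in S_q$ has degree $\leq2B$. Then $a(u+tv)(v)$ has degree $<q$ in $t$, and its coefficients have degree $<q$ in $(u,v)$. So the hypothesis holds as a polynomial identity, and $\deg a\leq B$ by the first paragraph.

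Now suppose that $a\in S_q$ has the least possible degree $E>B$. We have just seen that $E>2B$. By (H1) and minimality, all $\partial^{[\gamma]}a$ with $\gamma\neq0$ have degree $\leq B$. By (H2), the exponent of a monomial of degree $E$ in $a$ is not a sum of two nonzero exponents without carries. Hence $E$ is a power of $p$ with $2\leq E\leq q/p$, and the top part of $a$ is $\sum c_{ij}x_i^E\,dx_j$. The coefficient of $t^E$ in $a(tv)(v)$ is $\sum c_{ij}v_i^Ev_j$. It vanishes on $\F_q^d$ and has degree $E+1<q$. So all $c_{ij}$ are zero, a contradiction.
\end{proof}

\begin{lem}\label{lem:hartogs}
Let $f:Y\to\PP^d_\kappa$ be finite flat, and \'etale over a nonempty open set $U=\{\Delta\neq0\}\subset\mathbb{A}^d$. Let $\omega$ assign a cotangent vector to each closed point of $f^{-1}(U)$. Suppose that for each line $\Lambda$ meeting $U$, with $C=f^{-1}(\Lambda)$, there is a global section $\eta$ of the dualizing sheaf $\omega_C$ that agrees with $\omega$ on the tangent vectors of $C\cap f^{-1}(U)$.

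Then $\omega$ is a regular $1$-form on $f^{-1}(U)$.
\end{lem}

\begin{proof}
For a regular function $b$ on $f^{-1}(\mathbb{A}^d)$, set
$$a_b(x)=\Delta(x)\sum_{f(y)=x}b(y)\,\omega_y\circ(df_y)^{-1}\quad\text{for }x\in U,$$
and set $a_b(x)=0$ when $\Delta(x)=0$. The function $b$ extends to a section of $f^*\cO(m)$ for some $m$. On a line $t\mapsto u+tv$ meeting $U$, the trace of $b\eta$ is a global section of $\omega_\Lambda(m)$. It is therefore $h(t)dt$ for a polynomial $h$ of degree $\leq m-2$. We get
$$a_b(u+tv)(v)=\Delta(u+tv)h(t)\quad\text{for all }t.$$
On the other lines $a_b$ vanishes. By Lemma \ref{lem:lines}, $a_b$ is a polynomial form.

Write the idempotent of the diagonal of $f^{-1}(U)\times_Uf^{-1}(U)$ as $\sum b_i'\otimes b_i$, with $b_i$ regular on $f^{-1}(\mathbb{A}^d)$. Then $\omega=\Delta^{-1}\sum b_i'\,f^*a_{b_i}$, which is regular.
\end{proof}

\begin{lem}\label{lem:quadratic}
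Let $T$ be a finite dimensional space over $k'=\F_q$, with $q\geq8$ if $p=2$. Let $g:T\to\F_p$ be such that $\lambda\mapsto g(w+\lambda v)-g(w)$ is additive on $k'$ for all $w,v\in T$. Then
$$g(w+v)-g(w)-g(v)+g(0)=\Tr\beta(w,v)$$
for an alternating $k'$-bilinear form $\beta$. If $p$ is odd, then $\beta=0$.
\end{lem}

\begin{proof}
If $p$ is odd, both $g(w)+g(v)$ and $g(w+v)+g(0)$ equal $2g((w+v)/2)$.

Let $p=2$. The $\kappa$-valued functions with the stated additivity form a space stable under translations. Restrict such a function to the lines through $0$. We see that each of its nonconstant monomials has degree congruent to a power of $2$ modulo $q-1$.

Write a monomial of $g$ as a product of distinct factors $x_i^{2^a}$ with $2^a<q$. By (H1) and (H2), the degree condition also applies to each nonempty subproduct. As $q\geq8$, neither $2^a+2^b$ with $a\neq b$ nor $3\cdot2^a$ is congruent to a power of $2$. So the only possible monomials are $1$, $x_i^{2^a}$ and $(x_ix_j)^{2^a}$.

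It follows that the left side $B(w,v)$ of the formula is biadditive, with $B(\lambda w,v)=B(w,\lambda v)$ and $B(\lambda v,v)=0$. Define $\beta$ by $B(\lambda w,v)=\Tr(\lambda\beta(w,v))$.
\end{proof}

\section{The congruence filtration}\label{sec:filtration}

In \S\ref{sec:filtration} and \S\ref{sec:forms}, the scheme $\cX$ is smooth and projective over $O$, with geometrically connected fibers of dimension $d$.

\subsection{Relative curves}

A \emph{relative curve} is a flat projective $O$-scheme $\cC$ whose special fiber $C$ is reduced of pure dimension one. For $j\geq1$, put
$$P^j(\cC)=\ker\big(\Pic(\cC)\to\Pic(\cC\otimes O/\pi^j)\big).$$
By Grothendieck's existence theorem, $\Pic(\cC)$ is the Picard group of the $\pi$-adic completion $\widehat{\cC}$. Line bundles lift through each thickening because $H^2(C,\cO_C)=0$. Hence $h\mapsto1+\pi^jh$ induces a surjection
\begin{equation}\label{eqn:graded}
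H^1(C,\cO_C)\twoheadrightarrow P^j(\cC)/P^{j+1}(\cC).
\end{equation}

\begin{defn}
Let $G^j\subset\CH_0(X)$ be the subgroup generated by the classes $\varphi_*(c_1(L)\cap[\cC_K])$. Here $\varphi:\cC\to\cX$ runs over the $O$-morphisms from relative curves, and $L\in P^j(\cC)$.
\end{defn}

We have $G^1\subset\ker(\spe)$, and $G^j/G^{j+1}$ is killed by $p$. A relative curve over $O'$ is also a relative curve over $O$. So the groups $G^j$ are preserved by push-forward from unramified extensions.

\begin{lem}\label{lem:root}
If $j>pe/(p-1)$, then $G^j\subset pG^1$.
\end{lem}

\begin{proof}
Since $j-e>e/(p-1)$, the logarithm shows that the $p$-th power map $1+\pi^{j-e}\cO_{\widehat{\cC}}\to1+\pi^j\cO_{\widehat{\cC}}$ is an isomorphism of sheaves. Taking $H^1$ gives $P^j(\cC)=pP^{j-e}(\cC)$.
\end{proof}

\begin{lem}\label{lem:congruent}
If $x,x'\in\cX(O')$ are congruent modulo $\pi^j$, then the push-forward of $[x']-[x]$ to $X$ lies in $G^j$.
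\end{lem}

\begin{proof}
By Lemma \ref{lem:bertini}, both sections lie on a smooth relative curve $\cC\subset\cX_{O'}$. On it we have $\cO(x'-x)\in P^j(\cC)$.
\end{proof}

\subsection{The kernel of specialization}

\begin{lem}\label{lem:cycle}
If a zero-cycle on $X$ specializes to the cycle $0$ on $Y$, then its class lies in $G^1$.
\end{lem}

\begin{proof}
For each closed point $y\in Y$, fix a lift $\tilde y\subset\cX$ that is finite \'etale over $O$. The generic fibers of these lifts define a homomorphism $\theta:Z_0(Y)\to\CH_0(X)/G^1$. It suffices to show that $[x]=\theta(\spe x)$ for each closed point $x\in X$.

Let $L=K(x)$, with residue field $k'$ and ramification index $e'$ over $K$. The $O$-algebra $O_L$ is generated by one element. Together with $x$, this element gives a closed immersion $Z=\Spec O_L\hookrightarrow\cX\times\PP^1$. By Lemma \ref{lem:bertini}, $Z$ lies on a smooth relative curve $\cC\subset\cX\times\PP^1$. Its special fiber is the divisor $e'c$ for a closed point $c\in C$. If $\tilde c\subset\cC$ is an \'etale lift of $c$, then $\cO(Z-e'\tilde c)\in P^1(\cC)$.

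Let $y$ be the image of $c$. Both $\tilde c$ and $\tilde y$ give sections of $\cX_{O'}$, and these are congruent modulo $\pi$. By Lemma \ref{lem:congruent},
$$[x]=e'[k':k(y)]\,\theta(y)=\theta(\spe x)\quad\text{in }\CH_0(X)/G^1.\qedhere$$
\end{proof}

\begin{prop}\label{prop:kernel}
Every element of $\ker(\spe)/G^1$ has finite order prime to $p$. In particular, $G^1/p\simeq\ker(\spe)/p$.
\end{prop}

\begin{proof}
Let $Z\to Y$ be the normalization of an integral curve in $Y$, and let $\phi\in k(Z)^\times$. By Lemma \ref{lem:cycle}, it suffices to find a zero-cycle with class in $G^1$ that specializes to a prime-to-$p$ multiple of the image of $\mathrm{div}(\phi)$. We may make finite extensions of $k$ of degree prime to $p$ and then push forward. Since $k$ has an infinite tower of such extensions, general choices are available.

A projective embedding of $Z$ gives a closed immersion $Z\subset Y\times\PP^a$ with $a\geq3$. Let $I$ be its ideal, let $s=d+a-1$, and embed $\cX\times\PP^a$ in a projective space. Take general forms $h_1,\dots,h_s$ of large degree $m$ vanishing on $Z$, and let $C\subset Y\times\PP^a$ be their zero scheme. Let $\delta$ be the determinant of the induced map $\cO_Z^s\to(I/I^2)(m)$. Then:
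\begin{enumerate}
\item[(a)] $C\setminus Z$ is smooth of dimension one, or empty;
\item[(b)] $\delta$ has only simple zeros, none of them in the support of $\mathrm{div}(\phi)$.
\end{enumerate}
Here (a) is Bertini's theorem, as the linear system embeds the complement of $Z$. For (b), the forms realize all $1$-jets of $(I/I^2)(m)$ at each geometric point of $Z$. Vanishing of the determinant to order two is a condition of codimension $\geq2$ on these jets.

Thus $C$ is a generically reduced local complete intersection curve, so it is reduced. It coincides with $Z$ near each point of $Z$ where $\delta\neq0$.

Choose $M$ prime to $p$ such that $\phi^M=1$ at all zeros of $\delta$. Let $\Phi$ be the rational function on $C$ equal to $\phi^M$ on $Z$ and to $1$ on the other components. We claim that $\Phi$ is a unit at each zero $z$ of $\delta$. Near $z$, express the $h_i$ in terms of $s$ generators of $I$, and let $\tilde\delta$ be the determinant of the resulting matrix. Cramer's rule gives $\tilde\delta I\cO_C=0$, so $\tilde\delta$ vanishes on $C\setminus Z$. On $Z$ it is a uniformizer at $z$, so $\phi^M=1+\tilde\delta c$ on $Z$ for some $c\in\cO_{C,z}$. Hence $\Phi=1+\tilde\delta c$, which proves the claim.

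Therefore $M\,\mathrm{div}(\phi)$ is a principal Cartier divisor on $C$, supported at smooth points. Lift the $h_i$ to $O$. They cut out a relative curve $\cC\subset\cX\times\PP^a$ with special fiber $C$. Lift each point of $M\,\mathrm{div}(\phi)$ to a divisor on $\cC$ that is \'etale over $O$. The resulting divisor has class in $P^1(\cC)$, and its image in $X$ is the required cycle.
\end{proof}

\section{Characters and differential forms}\label{sec:forms}

Fix $j\geq1$ and a homomorphism $\chi:G^j/G^{j+1}\to\F_p$. We apply $\chi$ to cycles over unramified extensions by first pushing them forward to $X$.

Let $x\in\cX(O')$ reduce to $y\in Y(k')$, and let $v\in T_y$ be a tangent vector. For $i\geq1$, we write $x+\pi^iv$ for any section that is congruent to $x$ modulo $\pi^i$ and differs from it by $v$ modulo $\pi^{i+1}$.

\subsection{On one residue disc}

Let $\varphi:\cC\to\cX_{O'}$ be a morphism from a relative curve over $O'$. By \eqref{eqn:graded}, $\chi$ induces an $\F_p$-linear functional on $H^1(C,\cO_C)$. By Serre duality, it equals $-\Tr\langle\,\cdot\,,\eta_\cC\rangle$ for a unique
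$$\eta_\cC\in H^0(C,\omega_C).$$
The form $\eta_\cC$ is compatible with extensions of $k'$, because the norm of line bundles corresponds to the trace under \eqref{eqn:graded}.

Let $c\in\cC(O')$ pass through a smooth point of $C$, with local equation $s$. The section $s=\pi^j\lambda$ differs from $c$ by the Cartier divisor $1-\pi^j\lambda/s$ at that point. Under \eqref{eqn:graded} this is the class of the principal part $-\lambda/s$. So for each tangent vector $\tau$ of $C$ at that point,
\begin{equation}\label{eqn:residue}
\chi\big([\varphi(c+\pi^j\tau)]-[\varphi(c)]\big)=\Tr\eta_\cC(\tau).
\end{equation}

For $x\in\cX(O')$ and $v\in T_y$, put
$$g_x(v)=\chi([x+\pi^jv]-[x]).$$
This is well defined by Lemma \ref{lem:congruent}, and
\begin{equation}\label{eqn:cocycle}
g_x(w+v)=g_x(w)+g_{x+\pi^jw}(v).
\end{equation}
If $v\neq0$, Lemma \ref{lem:bertini} gives a smooth relative curve through $x$ and any chosen section $x+\pi v$. Its special fiber is tangent to $v$. By \eqref{eqn:residue}, there is a unique $\eta(x;v)\in k'$ with
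$$g_x(\lambda v)=\Tr(\lambda\,\eta(x;v))\quad\text{for all }\lambda\in k'.$$
We put $\eta(x;0)=0$. Now \eqref{eqn:residue} reads
\begin{equation}\label{eqn:compare}
\eta_\cC(\tau)=\eta(\varphi(c);d\varphi(\tau)).
\end{equation}
In particular $\eta(x;v)$ is compatible with extensions of $k'$. It is homogeneous of degree one in $v$. It is equivariant for $\mathrm{Gal}(\bar k/k)$, since conjugate cycles have the same push-forward.

\begin{lem}\label{lem:depend}
The value $\eta(x;v)$ depends on $x$ only modulo $\pi^2$, and $\eta(x+\pi\lambda v;v)=\eta(x;v)$ for all $\lambda$.
\end{lem}

\begin{proof}
Let $v\neq0$ and $\lambda\neq0$. For any choice of the section $x'=x+\pi\lambda v$, take a smooth relative curve $\cC$ through $x$ and $x'$. By \eqref{eqn:compare}, we have $\eta(x;v)=\eta_\cC(v)=\eta(x';v)$. If $x''\equiv x$ modulo $\pi^2$, the same $x'$ is a choice of $x''+\pi\lambda v$. Hence $\eta(x'';v)=\eta(x';v)=\eta(x;v)$.
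\end{proof}

\begin{lem}\label{lem:beta}
For each $y\in Y(\bar k)$ there is an alternating bilinear form $\beta_y$ on $T_y$ such that, for all unramified lifts $x$ of $y$,
\begin{equation}\label{eqn:beta}
\eta(x+\pi w;v)-\eta(x;v)=\beta_y(w,v).
\end{equation}
If $j=1$ and $p$ is odd, then $\beta_y=0$.
\end{lem}

\begin{proof}
It is enough to treat one lift $x$, since additivity in $w$ then gives the formula for the others.

Suppose $j\geq2$. By Lemma \ref{lem:depend}, $g_{x+\pi^jw}=g_x$. By \eqref{eqn:cocycle}, $g_x$ is additive, so $\eta(x;\cdot)$ is linear. The same holds for all other lifts. By Lemma \ref{lem:depend} again, the map $w\mapsto\eta(x+\pi w;\cdot)$ satisfies the hypothesis of Lemma \ref{lem:lines} with $m=0$. So it is affine, and its linear part is alternating.

Suppose $j=1$. Then \eqref{eqn:cocycle} gives
$$g_x(w+\lambda v)-g_x(w)=\Tr(\lambda\,\eta(x+\pi w;v)).$$
Apply Lemma \ref{lem:quadratic} to $g_x$ over all sufficiently large $k'$. Replacing $v$ by $\lambda v$ in its conclusion gives \eqref{eqn:beta}.
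\end{proof}

\subsection{Algebraicity}

\begin{prop}\label{prop:forms}
The forms $\beta_y$ define a regular $2$-form $\beta$ on $Y_{\bar k}$. If $\beta=0$, then there is $\omega\in H^0(Y,\Omega^1_Y)$ with $\eta(x;v)=\omega_y(v)$ for all $x$ and $v$. If moreover $\omega=0$, then $\chi=0$.
\end{prop}

\begin{proof}
Fix $y_0\in Y(\bar k)$. Over a large $k'$, choose forms $s_1,\dots,s_d$ of the same degree that vanish at $y_0$ and cut out a finite reduced subscheme of $Y$. Choose a form $s_0$ of that degree with no zero on this subscheme. Lifting these forms, we obtain a finite morphism $f:\cX_{O'}\to\PP^d_{O'}$. It is flat because both schemes are regular of the same dimension. Its special fiber is \'etale over a principal open neighborhood $U\subset\mathbb{A}^d$ of $f(y_0)$. If a line over an unramified extension of $O'$ has special fiber meeting $U$, then its preimage under $f$ is a relative curve. Indeed, the special fiber of the preimage is flat and generically \'etale over a line, hence reduced.

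Fix $w\in\bar k^d$, and let $t\mapsto u+tv$ be a line meeting $U$, with preimage $C$. Lift $u,v,w$ to an unramified extension. Let $\cC$ and $\cC'$ be the preimages of the projective lines
$$t\mapsto\tilde u+t\tilde v\qquad\text{and}\qquad t\mapsto\tilde u+\pi\tilde w+t\tilde v.$$
Both have special fiber $C$. Let $y\in C\cap f^{-1}(U)$, and lift the corresponding value of $t$. Since $f$ is \'etale at $y$, we get sections $x$ of $\cC$ and $x'$ of $\cC'$ through $y$, with $x'=x+\pi\,df_y^{-1}(w)$. By \eqref{eqn:compare} and \eqref{eqn:beta},
$$(\eta_{\cC'}-\eta_\cC)(\tau)=\beta_y(df_y^{-1}(w),\tau)$$
for $\tau$ tangent to $C$ at $y$. By Lemma \ref{lem:hartogs}, the contraction of $\beta$ with $df^{-1}(w)$ is regular on $f^{-1}(U)$. As $w$ and $y_0$ are arbitrary, $\beta$ is regular.

Suppose $\beta=0$. Then $\eta(x;v)$ and $g_x$ depend on $x$ only through $y$. By \eqref{eqn:cocycle}, $\omega_y:=\eta(x;\cdot)$ is linear. By \eqref{eqn:compare}, Lemma \ref{lem:hartogs} applies to $\omega$, using the forms $\eta_\cC$. So $\omega$ is regular near each $y_0$. It is defined over $k$ by Galois equivariance.

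If also $\omega=0$, then \eqref{eqn:compare} shows that every $\eta_\cC$ vanishes on the smooth locus of $C$. As $C$ is reduced and $\omega_C$ is torsion free, $\eta_\cC=0$. Thus $\chi$ kills all generators of $G^j$.
\end{proof}

\subsection{The local results}

\begin{thm}\label{thm:local}
Let $\cX$ be smooth and projective over $O$ with geometrically connected fibers.
\begin{enumerate}
\item If $H^0(Y,\Omega_Y^1)=H^0(Y,\Omega_Y^2)=0$, then $\ker(\spe)$ is $p$-divisible.
\item If $e=1$ and $p$ is odd, then $\dim_{\F_p}\ker(\spe)/p\leq\dim_{\F_p}H^0(Y,\Omega_Y^1)$.
\end{enumerate}
\end{thm}

\begin{proof}
By Proposition \ref{prop:kernel}, we may replace $\ker(\spe)$ by $G^1$.

In case (1), Proposition \ref{prop:forms} gives $G^j=G^{j+1}$ for all $j$. So $G^1=pG^1$ by Lemma \ref{lem:root}.

In case (2), Lemma \ref{lem:root} gives $G^1/p=G^1/G^2$. By Lemma \ref{lem:beta} and Proposition \ref{prop:forms}, the linear map $\chi\mapsto\omega$ embeds the dual of this space in $H^0(Y,\Omega_Y^1)$.
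\end{proof}

\begin{cor}\label{cor:threefold}
If $\cX\subset\PP^n_O$ is a smooth complete intersection of relative dimension $3$, then $A_0(X)$ is divisible.
\end{cor}

\begin{proof}
The variety $Y_{\bar k}$ is simply connected by the Lefschetz theorem, so $A_0(Y)=0$ by Theorem \ref{thm:KS}. It has no nonzero regular $1$-forms or $2$-forms by \cite{De}. Apply Theorem \ref{thm:local}(1) at $p$ and Theorem \ref{thm:SS}(1) at the other primes.
\end{proof}

\begin{cor}\label{cor:albanese}
Suppose that $e=1$ and $p$ is odd. Let $\alpha:\cX\to\cA$ be a morphism to an abelian scheme with special fiber $B$. Suppose that
$$H^0(B,\Omega_B^1)\to H^0(Y,\Omega_Y^1)\quad\text{and}\quad H^1(B,\cO_B)\to H^1(Y,\cO_Y)$$
are bijective. Then $A_0(X)/p^r\simeq\cA(K)/p^r$ for all $r\geq1$.
\end{cor}

\begin{proof}
Let $\cA^1=\ker(\cA(O)\to B(k))$. The logarithm shows that $\cA^1$ is a finite free $\Z_p$-module with $\cA^1/p=\mathrm{Lie}(B)$.

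The push-forward of $[x+\pi v]-[x]$ lies in $\ker(\spe)$, and its image in $\mathrm{Lie}(B)$ is $\Tr_{k'/k}(d\alpha(v))$. These elements span $\mathrm{Lie}(B)$ over $\F_p$. Otherwise, by the nondegeneracy of the trace, some nonzero invariant form on $B$ would pull back to zero on $Y$. Hence $\ker(\spe)/p\to\cA^1/p$ is surjective. By Theorem \ref{thm:local}(2) it is bijective. Since $\cA^1$ is free, it follows that $\ker(\spe)/p^r\simeq\cA^1/p^r$.

The Artin--Schreier sequence and the second hypothesis show that Corollary \ref{cor:KS} applies with $\ell=p$. Thus $A_0(Y)\{p\}\simeq B(k)\{p\}$. Both $A_0(X)\to A_0(Y)$ and $\cA(K)\to B(k)$ are surjective by Hensel's lemma. The five lemma finishes the proof.
\end{proof}

\section{Hypersurfaces with mild reduction}

In this section $n\geq5$, and $\cX\subset\PP^n_O$ is a flat hypersurface of degree $D\geq3$ with $X$ smooth and $Y$ mild. Since its singular locus is finite, $Y$ is geometrically integral.

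\subsection{Moving away from the singular points}

\begin{lem}\label{lem:move}
The group $\CH_0(X)$ is generated by closed points that specialize to the smooth locus of $Y$.
\end{lem}

\begin{proof}
Call a class \emph{good} if it lies in the subgroup generated by such points. Push-forwards of good classes from finite extensions are good. So it suffices to show that $[x]$ is good when $x\in\cX(O)$ reduces to a singular point $y$.

Choose affine coordinates over $O$ centered at $x$. Since $X$ is smooth, the equation is
$$c\lambda+Q_2+Q_3+\cdots,$$
with $0\neq c\in\pi O$ and $\lambda$ a primitive linear form. By mildness, the reduction of $\{\lambda=Q_2=0\}\subset\PP^{n-1}$ is a geometrically integral quadric of positive dimension, and $Q_3$ does not vanish identically on it. Let $k'/k$ have sufficiently large degree $m$. By the Lang--Weil estimates and Hensel's lemma, there are primitive vectors $v_2,v_3$ over $O'$ such that
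$$\lambda(v_2)=0,\quad Q_2(v_2)\in O'^\times,\qquad\lambda(v_3)=Q_2(v_3)=0,\quad Q_3(v_3)\in O'^\times.$$
We may also arrange that the line $\Lambda_i$ through $x$ with direction $v_i$ contains no singular point of $Y$ other than $y$.

On $\Lambda_i$ the equation is $t^i$ times a polynomial with unit constant term. So $\Lambda_i$ cuts out the cycle $i[x]+R_i$ on the generic fiber, and all points of $R_i$ specialize to smooth points of $Y$. This cycle is rationally equivalent to the section by any line not contained in the generic fiber. For large $m$, there is such a line whose reduction avoids the singular locus of $Y$. Hence $2[x]$ and $3[x]$ are good over $O'$. Pushing forward, $m[x]$ is good for all large $m$, and so $[x]$ is good.
\end{proof}

\subsection{Divisibility}

\begin{prop}\label{prop:mild}
The group $A_0(X)$ is divisible.
\end{prop}

\begin{proof}
Suppose first that there is $x_0\in\cX(O)$ with smooth reduction. By Lemma \ref{lem:move}, $A_0(X)$ is generated by push-forwards of classes $[x]-[x_0]$, where $L/K$ is finite and $x\in\cX(O_L)$ has smooth reduction. Since $\dim Y\geq4$, Lemma \ref{lem:bertini} applies over $O_L$ with $r=3$. So $x$ and $x_0$ lie on a smooth complete intersection of relative dimension $3$ contained in $\cX_{O_L}$. By Corollary \ref{cor:threefold}, $A_0(X)$ is a sum of divisible subgroups.

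In general, such an $x_0$ exists over the unramified extension of each sufficiently large degree $m$. So $mA_0(X)$ lies in the maximal divisible subgroup of $A_0(X)$. Take two coprime values of $m$.
\end{proof}

\section{The proofs of the main theorems}

\subsection{Almost all primes}

\begin{proof}[Proof of Theorem \ref{thm:A}]
(1) Let $\alpha:X\to P$ be the Albanese morphism, where $P$ is a torsor under $A$. It induces isomorphisms on $H^0(\Omega^1)$ and on $H^1(\cO)$. Over $\overline F$ it induces an isomorphism on $H^1(-,\Z/\ell)$ whenever $H_1(X(\mathbb{C}),\Z)$ has no $\ell$-torsion.

Choose a finite set $S$ of finite places containing those above $2$ and those ramified over $\Q$. Enlarge it so that $X$, $A$, $P$ and $\alpha$ extend to smooth projective models outside $S$, and so that the two coherent isomorphisms hold on all closed fibers. For finite $v\notin S$, the model of $P$ is a trivial torsor over the integers of $F_v$, by Lang's theorem and Hensel's lemma.

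Let $N$ be divisible by the residue characteristics of $S$ and by the order of the torsion of $H_1(X(\mathbb{C}),\Z)$. There are three kinds of finite places.

If $v\in S$, then $A_0(X_v)/\ell=0$ for almost all $\ell$ by Corollary \ref{cor:SS}. Also $A(F_v)/\ell=0$ for almost all $\ell$, since $A(F_v)$ has a pro-$p$ subgroup of finite index, where $p$ is the residue characteristic. Enlarge $N$ so that both groups vanish for all $v\in S$ and $\ell\nmid N$.

If $v\notin S$ and $v\nmid\ell$, let $Y$ and $B$ be the reductions of $X$ and $A$ over the residue field $k$. By smooth and proper base change, Corollary \ref{cor:KS} applies. Together with Theorem \ref{thm:SS}(1), it gives
$$A_0(X_v)/\ell^r\simeq A_0(Y)/\ell^r\simeq B(k)/\ell^r\simeq A(F_v)/\ell^r.$$

If $v\mid\ell$, then $v\notin S$, and Corollary \ref{cor:albanese} applies.

\medskip

(2) Each point of $A(F)$ is the image of a zero-cycle of degree zero over a finite extension of $F$. So the cokernel of $A_0(X)\to A(F)$ is torsion, and it is finite by the Mordell--Weil theorem. Enlarge $N$ to be divisible by its order and by the degree of some closed point of $X$. Let $\ell\nmid N$. As $\ell$ is odd, the archimedean places do not contribute.

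Let $(z_v)\in\prod_vA_0(X_v)^\wedge_\ell$ be orthogonal to $\Br(X)\{\ell\}$, and let $a_v\in A(F_v)^\wedge_\ell$ be the image of $z_v$. Let $A^\vee=\Pic^0_X$ and $\xi\in H^1(F,A^\vee)\{\ell\}$. Since $H^3(F,\mathbb{G}_m)=0$, the image of $\xi$ in $H^1(F,\Pic(X_{\overline F}))$ comes from an algebraic class $b\in\Br(X)\{\ell\}$. Up to a universal sign, the local pairing of $b$ with $z_v$ is the Tate pairing of $\xi$ with $a_v$. For curves this is Lichtenbaum's comparison \cite{Li}. The general case follows by functoriality, as every zero-cycle on $X_v$ lies on a smooth geometrically connected curve.

Thus $(a_v)$ is orthogonal to $H^1(F,A^\vee)\{\ell\}$. When $\Sha(A)\{\ell\}$ is finite, the Cassels--Tate sequence
$$A(F)^\wedge_\ell\to\prod_vA(F_v)^\wedge_\ell\to\Hom(H^1(F,A^\vee)\{\ell\},\Q/\Z)$$
is exact \cite[I.6.13, I.6.14]{Mi}. So $(a_v)$ comes from $A(F)^\wedge_\ell$. By the choice of $N$, it comes from some $z\in A_0(X)^\wedge_\ell$. By (1), the image of $z$ at each $v$ is $z_v$. This proves $(\mathrm{E}_0)_\ell$.

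Now let $(z_v)$ lie in the kernel of the second map of \eqref{eqn:E}. Pair it with the classes in $\Br(F)$ that have invariants $1/\ell^r$ and $-1/\ell^r$ at two finite places, and $0$ elsewhere. We find that $\deg z_v\in\Z_\ell$ is independent of the finite place $v$. By the choice of $N$, some element of $\CH_0(X)^\wedge_\ell$ has this degree. Subtract it. The degree map splits over its image in $\Z$, so the resulting family lies in $\prod_vA_0(X_v)^\wedge_\ell$. Then $(\mathrm{E}_0)_\ell$ gives $(\mathrm{E})_\ell$.
\end{proof}

\subsection{All primes for hypersurfaces}

\begin{proof}[Proof of Theorem \ref{thm:B}]
(1) The group $A_0(X_v)$ is divisible for every $v$. For finite $v$ this is Proposition \ref{prop:mild}, and for real $v$ it follows from \cite{CTI}. Hence the middle term in $(\mathrm{E}_0)_\ell$ is zero for all $\ell$.

Suppose that $z_0$ is a zero-cycle of degree one. The degree identifies $\CH_0(X_v)^\wedge_\ell$ with $\Z_\ell$ for finite $v$. For real $v$ the set $X(F_v)$ is nonempty, and the degree identifies $\CH_0'(X_v)$ with $\Z/2$. As above, a family orthogonal to $\Br(F)\{\ell\}$ has the same degree $\delta$ at all finite places. When $\ell=2$, pair it with the quaternion algebra ramified at one real place and one finite place. This shows that its degree at the real place is $\delta$ modulo $2$. So the family is the image of $\delta z_0$.

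\medskip

(2) Let $V$ be the affine space over $\Z$ of forms of degree $D$. Let $V_0\subset V$ be the hyperplane of forms vanishing at $(1:0:\cdots:0)$. The forms that are zero or not mild make up a constructible subset of $V$. Let $W$ be the closure of its generic fiber in $V_\Q$.

We claim that $W$ has codimension $\geq2$. It lies in the discriminant hypersurface, which is irreducible, so it suffices to see that a general singular form is mild. By Bertini's theorem, a general form singular at a given point has no other singular point. Its $Q_2$ has rank $n\geq5$, so it is irreducible on every hyperplane. The variety $\{Q_2=Q_3=0\}\subset\PP^{n-1}$ is irreducible of degree $6$ and dimension $n-3$, so it contains no quadric of dimension $n-3$. This proves the claim.

Each component of $W$ is stable under $\mathrm{GL}_{n+1}$, so no component of positive dimension lies in $V_{0,\Q}$. Therefore $W\cap V_{0,\Q}$ has codimension $\geq2$ in $V_{0,\Q}$ as well.

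Let $V'$ be $V$ or $V_0$, and let $\mu_p$ be the proportion of mild forms in $V'(\F_p)$. By constructibility, for almost all $p$ the remaining forms lie on the reduction of a fixed subscheme of codimension $\geq2$. Thus $\mu_p=1-O(p^{-2})$, and Ekedahl's sieve applies (\cite{Ek}, \cite[\S9.3]{PS}). Take a nonempty open cone in $V'(\mathbb{R})$ with boundary of measure zero, occupying a proportion $\mu_\infty>0$ of the unit box. The sieve shows that the integral forms in this cone that are mild modulo every prime have density $\mu_\infty\prod_p\mu_p$.

Each $\mu_p$ is positive, because there is a smooth hypersurface of degree $D$ over $\F_p$ with a rational point. If $p\nmid D$, take $x_0^D-x_1^D-\cdots-x_n^D$. If $p\mid D$, take Gabber's example $x_0^D+\sum_{i=0}^{n-1}x_ix_{i+1}^{D-1}$ from \cite[\S11.4]{KaSa}. At a singular point its partial derivatives successively force $x_1=\cdots=x_n=0$, and then $x_0=0$. It vanishes at $(0:\cdots:0:1)$. In either case, a linear change of coordinates moves the point to $(1:0:\cdots:0)$.

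Finally, the real locus of $x_0^D-x_1^D-\cdots-x_n^D$ is a sphere for even $D$, and is homeomorphic to $\PP^{n-1}(\mathbb{R})$ for odd $D$. After a linear change of coordinates this form lies in $V'(\mathbb{R})$. By Ehresmann's theorem, all forms in a small open cone around it are smooth with connected real locus. We use this cone in the sieve and apply (1).
\end{proof}

\end{document}
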